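\documentclass[11pt,leqno]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{rk}{Remark}

\newcommand{\n}{\noindent}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Semi-nuclear $C^*$-algebras and the bidual of a reduced group $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a semi-nuclear $C^*$-algebra need not be nuclear. There is a separable exact $C^*$-algebra with exactly one non-injective factor representation, and that representation is of type III. Each of the types ${\rm II}_1$, ${\rm II}_\infty$, ${\rm III}_\lambda$ $(0<\lambda\le 1)$ can occur in this way, while ${\rm III}_0$ cannot. The same argument computes the bidual of the reduced $C^*$-algebra of any non-elementary hyperbolic group $G$: it is $VN(G)\oplus{\cl O}_2^{**}$. Thus the regular representation is the only obstruction to the nuclearity of $C^*_\lambda(G)$.
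\end{abstract}

\bigskip
\n 2020 Math.\ Subject Classification: Primary 46L05. Secondary: 46L06, 46L07, 46L10, 22D25.
\bigskip

In 1976--77, Connes \cite{C2} and Choi--Effros \cite{CE} proved that a $C^*$-algebra $A$ is nuclear iff every representation of $A$ generates an injective von Neumann algebra. How many representations have to be tested? This question came up in Pisier's work on Kadison's similarity problem. He called $A$ \emph{semi-nuclear} if every \emph{semifinite} von Neumann algebra generated by a representation of $A$ is injective, and he showed in \cite{P1} that similarity degree at most $2$ implies semi-nuclearity. Whether semi-nuclearity is really weaker than nuclearity was left open. The later note \cite{P4} went around the question, and obtained nuclearity directly from a new decomposition theorem. Kadison's problem has recently been solved \cite{OA1}, and there are new characterizations of injectivity in \cite{PR}, but to our knowledge the question on semi-nuclearity has remained unanswered.

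For a von Neumann algebra, injectivity is always decided by a semifinite algebra, namely its core, so one might expect the two notions to agree. We show that they do not. The examples rest on a phenomenon that seems to be new even for the free group: a non-nuclear $C^*$-algebra can owe its non-nuclearity to one single representation.

We say that a representation $\pi$ of $A$ is injective, semifinite, etc., when $\pi(A)''$ is so. The word ``injective'' never means one-to-one below. Representations are non-degenerate and are counted up to quasi-equivalence, so they correspond to the direct summands of $A^{**}$. We write $\otimes$ for the minimal tensor product, $\vt$ for the von Neumann tensor product, and $\bar A$ for the complex conjugate of $A$. For background, in particular the permanence properties of injectivity, see \cite{BO,T}.

Our first result describes exactly which types are needed to test nuclearity.

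\begin{thm}\label{types}
\begin{itemize}
\item[(i)] For each of the types ${\rm II}_1$, ${\rm II}_\infty$ and ${\rm III}_\lambda$ $(0<\lambda\le1)$, there is a separable exact $C^*$-algebra $A$ such that
\[
A^{**}=M\oplus N,
\]
where $M$ is a non-injective factor of that type and $N$ is injective.
\item[(ii)] If a separable $C^*$-algebra has a non-injective factor representation of type ${\rm III}_0$, then it also has a non-injective semifinite factor representation.
\end{itemize}
\end{thm}

In type ${\rm III}_\lambda$ with $0<\lambda<1$, one can take for $A$ the unital $C^*$-algebra generated by the single operator $\ell(e)+\sqrt\lambda\,\ell(f)^*$ on the full Fock space over ${\bb C}e\oplus{\bb C}f$.

\begin{cor}\label{semi}
There is a separable exact semi-nuclear $C^*$-algebra that is not nuclear. Moreover, for a set $S$ of types of factors, the following are equivalent.
\begin{itemize}
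\item[(i)] A separable $C^*$-algebra is nuclear as soon as its factor representations with type in $S$ are injective.
\item[(ii)] $S$ contains ${\rm II}_1$, ${\rm II}_\infty$ and every ${\rm III}_\lambda$ with $0<\lambda\le 1$.
\end{itemize}
\end{cor}

\begin{proof}
If $M$ is of type III in Theorem \ref{types}(i), every semifinite direct summand of $A^{**}$ lies in $N$. So $A$ is semi-nuclear, and it is not nuclear since $M$ is not injective. The same part of the theorem gives (i) $\Rightarrow$ (ii). By \cite{C2,CE} and disintegration, a separable $C^*$-algebra is nuclear when all its factor representations are injective. Type I factors are injective, so the converse follows from Theorem \ref{types}(ii).
\end{proof}

We now turn to a countable group $G$. A unitary representation is \emph{tempered} if it extends to the reduced $C^*$-algebra $C^*_\lambda(G)$. The group is \emph{weakly amenable} if some net of finitely supported functions tends to $1$ pointwise and defines multipliers of the group von Neumann algebra $VN(G)$ with uniformly bounded c.b.\ norms. It is \emph{bi-exact relative to} a non-empty family $\cl G$ of subgroups if it is exact and there is a unital c.p.\ map $\theta\colon C^*_\lambda(G)\otimes C^*_\rho(G)\to B(\ell_2(G))$ such that
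\begin{equation}\label{biex}
ab-\theta(a\otimes b)\in K(G;{\cl G})\qquad(a\in C^*_\lambda(G),\ b\in C^*_\rho(G)).
\end{equation}
Here $\rho$ is the right regular representation, and $K(G;{\cl G})$ is the hereditary $C^*$-subalgebra generated by the projections onto the spaces $\ell_2(s\Lambda t)$, with $\Lambda\in\cl G$ and $s,t\in G$ (see \cite[Lemma 15.1.4]{BO}). When $\cl G$ consists of the trivial subgroup, $K(G;{\cl G})$ is the algebra of compact operators and $G$ is called bi-exact. Hyperbolic groups, including those with property (T), are weakly amenable and bi-exact. So are the discrete subgroups of simple Lie groups of rank one with finite center (see \cite{O2,CH,Sk,BO}).

\begin{thm}\label{groups}
Let $G$ be a countable weakly amenable group.
\begin{itemize}
\item[(i)] If $G$ is bi-exact and not amenable, then
\[
C^*_\lambda(G)^{**}\simeq VN(G)\oplus{\cl O}_2^{**},
\]
where the first summand corresponds to the regular representation and ${\cl O}_2$ is the Cuntz algebra. In particular, every tempered representation disjoint from the regular one is injective.
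\item[(ii)] Suppose $G$ is bi-exact relative to $\cl G$. Then a tempered representation of $G$ is injective as soon as it is disjoint from all the representations induced from tempered representations of members of $\cl G$.
\end{itemize}
\end{thm}

Part (ii) applies, for instance, to a product of two hyperbolic groups, with $\cl G$ formed of the two factors \cite[\S 15.3]{BO}. In the situation of (i) with $G$ an ICC group, the factor $VN(G)$ can be recognized among the representations of $C^*_\lambda(G)$ without reference to the trace. It can therefore be recovered even after tensoring with ${\cl O}_2$, which destroys both the trace and the $K$-theory.

\begin{cor}\label{rigid}
Let $G_1,G_2$ be ICC groups as in Theorem \ref{groups}(i), and let $B_1,B_2$ be non-zero separable unital nuclear $C^*$-algebras. If $C^*_\lambda(G_1)\otimes B_1\simeq C^*_\lambda(G_2)\otimes B_2$, then
\[
VN(G_1)\vt B(\ell_2)\simeq VN(G_2)\vt B(\ell_2).
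\]
\end{cor}

The closest earlier result is Ozawa's solidity theorem \cite{O1}. Starting from the property found by Akemann and Ostrand \cite{AO}, it shows that the relative commutant of a diffuse subalgebra of $VN(G)$ is injective; see \cite{DP} for later developments. From Ozawa we borrow the idea of removing the compact error in \eqref{biex} and then using local reflexivity. His argument, however, takes place inside the regular representation, and here we must reach representations disjoint from it. To do so we use decompositions into a row and a column, which can be moved from one representation to another by completely bounded maps. That device comes from the work of Pisier, Christensen--Sinclair and Haagerup on c.b.\ projections (see \cite{P2,CS,P3} and \cite[Ch.~23]{P5}).

\medskip
\n{\bf Notation.} For an $n$-tuple $x=(x_j)$ in a von Neumann algebra $P$, put
\begin{align*}
\|x\|_{R\cap C}&=\max\Big\{\Big\|\sum x_j^*x_j\Big\|^{1/2},\Big\|\sum x_jx_j^*\Big\|^{1/2}\Big\},\\
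\|x\|_{OH}&=\Big\|\sum x_j\otimes\bar x_j\Big\|_{\min}^{1/2},\\
[x]_P&=\inf\Big\{\Big\|\sum a_j^*a_j\Big\|^{1/2}+\Big\|\sum b_jb_j^*\Big\|^{1/2}\Big\},
\end{align*}
where the infimum is over all decompositions $x_j=a_j+b_j$ with $a_j,b_j$ \emph{in $P$}. Only the last quantity depends on the ambient algebra. It is weak-$*$ lower semicontinuous, by compactness. For a c.b.\ map $v\colon P\to Q$ we have
\begin{equation}\label{cb}
[v(x)]_Q\le\|v\|_{cb}[x]_P,\qquad \|v(x)\|_{OH}\le\|v\|_{cb}\|x\|_{OH}.
\end{equation}
The second inequality also holds when $v$ is defined only on the span of the $x_j$'s.

A $C^*$-algebra $A$ is \emph{locally reflexive} if every complete contraction from a finite dimensional operator space into $A^{**}$ is a pointwise weak-$*$ limit of complete contractions into $A$. The completely bounded approximation property implies exactness, and by Kirchberg's theorem exactness implies local reflexivity (see \cite{EH} and \cite[Ch.~9 and 12]{BO}).

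\medskip
We start from the decomposition theorem of \cite{P4} (Theorem 4 in the 2004 preprint).

\begin{thm}[\cite{P4}]\label{dec}
Suppose the von Neumann algebra $M\subset B(H)$ admits a cyclic vector. If an $n$-tuple $y$ in $M'$ satisfies $\|\sum w_jy_j\|\le\|w\|_{R\cap C}$ for every $n$-tuple $w$ in $M$, then $[y]_{M'}\le2$.
\end{thm}

The next two lemmas are known. The first is contained in the interpolation theorem of Pisier and Haagerup (\cite{P3}, \cite[Ch.~23]{P5}), and the second in \cite[Th.~2.9]{P2}. We give the short proofs.

\begin{lem}\label{std}
Let $M\subset B(H)$ be in standard form, with conjugation $J$. For every $n$-tuple $x$ in $M$,
\[
[x]_M\le2\Big\|\sum x_jJx_jJ\Big\|^{1/2}.
\]
\end{lem}

\begin{proof}
Put $T=\sum x_jJx_jJ$. We take for $H$ Haagerup's space $L_2(M)$, on which $wJxJ\xi=w\xi x^*$. Let $\xi=u|\xi|$ and $\eta=v|\eta|$ be unit vectors with their polar decompositions. Then
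\[
\langle w_j\xi x_j^*,\eta\rangle=\tr\Big(\big(|\eta^*|^{1/2}w_j|\xi^*|^{1/2}\big)\,u\,\big(|\xi|^{1/2}x_j^*|\eta|^{1/2}\big)\,v^*\Big).
\]
For positive unit vectors $h,k$ in $L_2(M)$ we have
\begin{align*}
\sum\|k^{1/2}x_jh^{1/2}\|_2^2&=\langle Th,k\rangle\le\|T\|,\\
\sum\|k^{1/2}w_jh^{1/2}\|_2^2&=\sum\tr(w_jh\,w_j^*k)\le\sum\|w_jh\|_2\|w_j^*k\|_2\le\|w\|_{R\cap C}^2.
\end{align*}
By Cauchy--Schwarz it follows that
\[
\Big\|\sum w_jJx_jJ\Big\|\le\|w\|_{R\cap C}\|T\|^{1/2}.
\]
If $M$ is $\sigma$-finite it has a cyclic vector in $H$, and Theorem \ref{dec} gives $[x]_M=[JxJ]_{M'}\le2\|T\|^{1/2}$.

In general, let $e\in M$ be a $\sigma$-finite projection. The algebra $eMe$ is standard on $eJeJH$, and the operator associated with $(ex_je)$ is the compression of $T$. Thus $[exe]_M\le2\|T\|^{1/2}$, and we let $e$ increase to $1$.
\end{proof}

\begin{lem}\label{crit}
Let $N$ be a von Neumann algebra. If there is a constant $C$ such that $[x]_N\le C\|x\|_{OH}$ for all finite tuples $x$ in $N$, then $N$ is injective.
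\end{lem}

\begin{proof}
By \eqref{cb}, the hypothesis passes to corners and to subalgebras that are ranges of conditional expectations, normal or not.

Suppose first that $N$ is finite. Let $u_1,\dots,u_n$ be unitaries, let $q\ne0$ be a central projection, and put $t=\sum qu_j\otimes\overline{qu_j}$. Using a tracial state equal to $1$ on $q$, we see that $[(qu_j)]_N\ge\sqrt n$. Hence $n\le C^2\|t\|$. The same inequality for the $n^m$ products of $m$ of the $u_j$'s reads $n^m\le C^2\|t^m\|$, so $\|t\|=n$. By Haagerup's criterion \cite[Lemma 2.2]{H}, this equality for all $(u_j)$ and $q$ means that $N$ is injective.

If $N$ is semifinite, its finite corners are injective, and hence so is $N$. Finally let $N$ be of type III. Its core is the fixed point algebra of an action of $\bb R$ on $N\vt B(L_2({\bb R}))\simeq N$, so it is the range of a conditional expectation. Being semifinite, the core is injective. By Takesaki duality $N$ is injective.
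\end{proof}

The following statement is the heart of the paper.

\begin{thm}\label{main}
Let $M\subset B(H)$ be in standard form, and let $A\subset M$ be a unital locally reflexive $C^*$-subalgebra. Let $\cl E$ be a set of projections on $H$, and let $\cl I$ be the norm closed right ideal of $B(H)$ generated by $\cl E$. Assume that
\begin{itemize}
\item[(a)] there is a c.b.\ map $\Psi\colon M\to A^{**}$ with $\Psi(a)=a$ for all $a\in A$;
\item[(b)] there is a contraction $\theta\colon A\otimes\bar A\to B(H)$ with $aJbJ-\theta(a\otimes\bar b)\in\cl I$ for all $a,b\in A$.
\end{itemize}
Let $p\in A^{**}$ be a central projection that is annihilated by every functional on $A$ of the form
\begin{equation}\label{func}
a\mapsto g(eae),\qquad e\in{\cl E},\quad g\text{ a state on }B(H).
\end{equation}
Then $pA^{**}$ is injective.
\end{thm}

\begin{proof}
Put $N=pA^{**}$ and $C=2\|\Psi\|_{cb}$. We will verify the hypothesis of Lemma \ref{crit}.

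\medskip
\n{\bf Claim.} There is a net $(c_\beta)$ in $A$, with $0\le c_\beta\le1$, that tends to $p$ $\sigma$-strongly in $A^{**}$ and satisfies
\begin{equation}\label{small}
\|c_\beta S\|\to0\qquad\text{for all }S\in\cl I.
\end{equation}

Indeed, Kaplansky's theorem gives a net $(c_\beta)$ with the first two properties. Let $e\in\cl E$. By the assumption on $p$, we have $g(ec_\beta e)\to0$ for every state $g$ on $B(H)$. The states span $B(H)^*$, so $ec_\beta e\to0$ for the weak topology of the \emph{Banach space} $B(H)$.

Fix $e_1,\dots,e_m\in\cl E$, $\varepsilon>0$, and a convex $\sigma$-strong neighborhood $V$ of $p$. We apply Mazur's theorem in $B(H)^m$ to a tail of the net contained in $V$. It gives a convex combination $c\in V$ with $\|e_ice_i\|<\varepsilon$ for all $i$. Then
\[
\|ce_i\|^2=\|e_ic^2e_i\|\le\|e_ice_i\|<\varepsilon.
\]
These convex combinations form a new net, for which $\|c_\beta e\|\to0$ for every $e\in\cl E$. Since the products $eS'$ with $e\in\cl E$ and $S'\in B(H)$ span a dense subspace of $\cl I$, the claim follows.

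\medskip
Now let $x$ be an $n$-tuple in $A$. By (b),
\[
T=\sum x_jJx_jJ=\theta\Big(\sum x_j\otimes\bar x_j\Big)+S\qquad\text{with }S\in\cl I.
\]
Put $y_j^\beta=c_\beta x_jc_\beta\in A$ and $d_\beta=(Jc_\beta J)c_\beta$. Since $M$ and $JMJ$ commute,
\[
\sum y_j^\beta Jy_j^\beta J=d_\beta Td_\beta.
\]
We have $\|d_\beta\|\le1$ and $\|d_\beta Sd_\beta\|\le\|c_\beta S\|$. So \eqref{small} gives
\[
\limsup_\beta\|d_\beta Td_\beta\|\le\|x\|_{OH}^2,
\]
and by Lemma \ref{std},
\[
\limsup_\beta\,[y^\beta]_M\le2\|x\|_{OH}.
\]

The decompositions just obtained lie in $M$. We move them to $A^{**}$ by $\Psi$, which fixes each $y_j^\beta$. By \eqref{cb},
\[
\limsup_\beta\,[y^\beta]_{A^{**}}\le C\|x\|_{OH}.
\]
In $A^{**}$ the net $y_j^\beta$ converges to $px_j$. Passing to the limit and multiplying by $p$, we obtain
\begin{equation}\label{onA}
[px]_N\le C\|x\|_{OH}\qquad(x\in A^n).
\end{equation}

Finally, let $x$ be an $n$-tuple in $N$. We apply local reflexivity to the inclusion of ${\rm span}(x_j)$ in $A^{**}$. By \eqref{cb}, this yields tuples $x^\gamma$ in $A$ that converge weak-$*$ to $x$ and satisfy $\|x^\gamma\|_{OH}\le\|x\|_{OH}$. Then $px^\gamma\to x$, so \eqref{onA} and lower semicontinuity give $[x]_N\le C\|x\|_{OH}$. By Lemma \ref{crit}, $N$ is injective.
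\end{proof}

Let $M\subset B(H)$ be in standard form and let $A\subset M$ be a unital weak-$*$ dense $C^*$-subalgebra. We call $A$ \emph{admissible in $M$} if the following two conditions hold.
\begin{itemize}
\item[(A1)] There is a net of normal finite rank maps $\Phi_\alpha\colon M\to A$ such that $\sup\|\Phi_\alpha\|_{cb}<\infty$ and $\|\Phi_\alpha(a)-a\|\to0$ for all $a\in A$.
\item[(A2)] There is a unital c.p.\ map $\theta\colon A\otimes\bar A\to B(H)$ such that $aJbJ-\theta(a\otimes\bar b)$ is compact for all $a,b\in A$.
\end{itemize}
By (A1), such an $A$ is exact. If $G$ is weakly amenable and bi-exact, then $C^*_\lambda(G)$ is admissible in $VN(G)$, since $J\lambda(g)J=\rho(g)$.

\begin{cor}\label{adm}
If $A$ is admissible in $M$, then $A^{**}=M\oplus N$ with $N$ injective. More generally, for every unital nuclear $C^*$-algebra $B$,
\[
(A\otimes B)^{**}=(M\vt B^{**})\oplus N_B\qquad\text{with $N_B$ injective}.
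\]
\end{cor}

\begin{proof}
Put ${\cl A}=A\otimes B$ and ${\cl M}=M\vt B^{**}$. Since $\cl A$ is weak-$*$ dense in $\cl M$, there is a central projection $z$ with $z{\cl A}^{**}={\cl M}$. We apply Theorem \ref{main} to ${\cl A}\subset\cl M$ and $p=1-z$. The algebra $\cl A$ is exact, hence locally reflexive. If $(L,J_B)$ is the standard form of $B^{**}$, then $\cl M$ is standard on $H\otimes L$ with conjugation $J\otimes J_B$. Let $\cl E$ be the set of the projections $e_\xi\otimes1$, where $e_\xi$ is the rank one projection onto a unit vector $\xi\in H$.

To check (a), note that $A$ and $B^{**}$ sit in ${\cl A}^{**}$ as commuting subalgebras, the second one normally. As $B^{**}$ is injective, hence semidiscrete, their product defines a $*$-homomorphism $\iota\colon A\otimes B^{**}\to{\cl A}^{**}$. The maps $\Phi_\alpha\otimes{\rm id}\colon{\cl M}\to A\otimes B^{**}$ have uniformly bounded c.b.\ norms and converge pointwise to the identity on $\cl A$. We take for $\Psi$ a pointwise weak-$*$ cluster point of $\iota\circ(\Phi_\alpha\otimes{\rm id})$.

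To check (b), note that by nuclearity $\theta_0(b\otimes\bar b')=bJ_Bb'J_B$ defines a $*$-homomorphism on $B\otimes\bar B$. We use the unital c.p.\ map $\theta\otimes\theta_0$. On elementary tensors the error has the form $k\otimes t$ with $k$ compact, and so it lies in $\cl I$. The general case follows by density.

Lastly, the functionals \eqref{func} have the form $\omega_\xi\otimes f$, where $\omega_\xi$ is a vector state and $f\in B^*$. They are normal on $\cl M$, so they annihilate $1-z$.
\end{proof}

\begin{rem}
Condition (a) of Theorem \ref{main} is necessary for the first conclusion of Corollary \ref{adm}. If $A^{**}=M\oplus N$ with $N$ injective, the map $A\to N$ extends to a unital c.p.\ map $\psi\colon M\to N$, and we can take $\Psi(x)=x\oplus\psi(x)$.
\end{rem}

\begin{rem}
Corollary \ref{adm} is an automatic normality statement. Let $\pi$ and $\sigma$ be commuting representations of an admissible $A$ and of an arbitrary $C^*$-algebra. Then the Hilbert space splits into two invariant parts. On one of them $\pi$ extends normally to $M$. On the other, $\pi(A)''$ is semidiscrete, so the product of $\pi$ and $\sigma$ is continuous for the minimal norm. For example, for hyperbolic $G$, an irreducible representation of $C^*_\lambda(G)\otimes_{\max}C^*_\lambda(G)$ either factors through the minimal tensor product or is normal in both variables.
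\end{rem}

To identify the injective summand we use a standard argument based on Glimm's theorem.

\begin{lem}\label{glimm}
Let $A$ be a separable unital $C^*$-algebra that is not of type {\rm I}. Suppose that $A^{**}=M\oplus N$, where $M$ has no non-zero injective direct summand and $N$ is injective and properly infinite. Then $N\simeq{\cl O}_2^{**}$.
\end{lem}

\begin{proof}
Let $U$ be the CAR algebra and let $W$ be the properly infinite part of $U^{**}$. It suffices to show that $N\simeq W$, since this applies in particular to $A={\cl O}_2$ and $M=0$. By the Cantor--Bernstein argument for central projections, it is enough to show that each of $N$ and $W$ is isomorphic to a direct summand of the other.

As $A$ is separable, $N$ is a direct sum of at most continuum many algebras $N_i$ with separable predual. Each $N_i$ is injective and properly infinite, so it is generated by a representation $\pi_i$ of $U$ (by \cite{C2,EW}; see \cite[Ch.~XVI]{T}). Choose pairwise inequivalent irreducible representations $\sigma_i$ of $U$. The representations $\sigma_i\otimes\pi_i$ of $U\otimes U\simeq U$ are pairwise disjoint, and they generate $B(\ell_2)\vt N_i\simeq N_i$. Hence $N$ is a summand of $W$.

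By Glimm's theorem in the form \cite[Th.~6.7.3]{Pe}, there is a closed projection $q\in A^{**}$ such that $qAq$ is a $C^*$-subalgebra of $A^{**}$ isomorphic to $U$. Since $1-q$ is an increasing limit of positive elements of $A$, for every state $f$ of $qAq$ the state $a\mapsto f(qaq)$ is supported by $q$. Thus $f$ extends normally to $qA^{**}q$, and therefore $qA^{**}q\simeq U^{**}$.

In particular, some projection $q'\le q$ satisfies $q'A^{**}q'\simeq W$. As $W$ is injective, $q'\in N$. As $q'$ is properly infinite and $N$ is a direct sum of $\sigma$-finite algebras, $q'$ is equivalent to its central support. Hence $W$ is a summand of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Put $A=C^*_\lambda(G)$.

(i) By Corollary \ref{adm}, $A^{**}=VN(G)\oplus N$ with $N$ injective. Suppose that $A^{**}$ had a non-zero finite injective summand $Q$. The map $A\to Q$ would extend to a unital c.p.\ map on $B(\ell_2(G))$. Composing it with a tracial state of $Q$ and restricting to $\ell_\infty(G)$, we would get an invariant mean on $G$, which is excluded. So $VN(G)$ has no injective summand and $N$ is properly infinite. Lemma \ref{glimm} now applies.

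(ii) Weak amenability gives (A1). Hence $A$ is locally reflexive, and a pointwise weak-$*$ cluster point of the maps $\Phi_\alpha\colon VN(G)\to A^{**}$ satisfies condition (a) of Theorem \ref{main}. Let $\cl E$ be the set of projections onto the spaces $\ell_2(s\Lambda t)$. Then $K(G;{\cl G})\subset\cl I$, so \eqref{biex} gives condition (b).

Let $e$ be the projection onto $\ell_2(s\Lambda t)$ and let $\Lambda'=s\Lambda s^{-1}$. We have $e\lambda(g)e=\lambda(g)e$ for $g\in\Lambda'$, and $e\lambda(g)e=0$ for $g\notin\Lambda'$. Thus a functional \eqref{func} is a positive functional on $C^*_\lambda(\Lambda')$ extended by zero to $G$. It is therefore a coefficient of a representation induced from a tempered representation of $\Lambda'$, or equivalently of $\Lambda$. If $\pi$ is disjoint from all such representations, its central support $p$ is annihilated by these functionals. By Theorem \ref{main}, $\pi(A)''\simeq pA^{**}$ is injective.
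\end{proof}

\begin{rem}
Neither weak amenability nor bi-exactness can be dropped from Theorem \ref{groups}(i). The group ${\bb Z}\times{\bb F}_2$ is weakly amenable, and ${\bb Z}^2\rtimes SL_2({\bb Z})$ is bi-exact \cite{O3}. Each of them has a non-amenable quotient by an infinite amenable normal subgroup. The regular representation of that quotient is tempered, non-injective, and disjoint from the regular representation of the group.
\end{rem}

\begin{rem}
The free group factors have recently been shown to be isomorphic \cite{OA2}. With Theorem \ref{groups}, this shows that the von Neumann algebra $C^*_\lambda({\bb F}_n)^{**}$ does not depend on $n\ge2$.
\end{rem}

We come to the type III examples. Let $K$ be a Hilbert space with orthonormal basis $\{e_k,f_k\mid1\le k\le m\}$, and let $F=\bigoplus_{d\ge0}K^{\otimes d}$ be the full Fock space. We write $\ell(\xi)$ and $r(\xi)$ for the left and right creation operators, and $Q_d$ for the projection onto $K^{\otimes d}$. Given $\lambda_1,\dots,\lambda_m\in(0,1)$, put
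\begin{equation}\label{fock}
y_k=\ell(e_k)+\sqrt{\lambda_k}\,\ell(f_k)^*,\qquad A=C^*(1,y_1,\dots,y_m),\qquad M=A''.
\end{equation}
This $M$ is one of Shlyakhtenko's free Araki--Woods factors, and we use the following facts from \cite{Sh}.
\begin{itemize}
\item The vacuum is cyclic and separating for $M$. The conjugation $J$ satisfies $J\ell(e_k)J=r(f_k)$ and $J\ell(f_k)J=r(e_k)$.
\item $M$ is a non-injective factor. It is of type ${\rm III}_{\lambda_1}$ if $m=1$, and of type ${\rm III}_1$ if $m=2$ and $\log\lambda_1/\log\lambda_2$ is irrational.
\end{itemize}
Both halves of the next lemma are essentially known. For (A1) see Houdayer and Ricard \cite{HR}, whose method goes back to Haagerup's radial multipliers. The argument for (A2) is that of \cite{AO}.

\begin{lem}\label{focklem}
The algebra $A$ in \eqref{fock} is admissible in $M$.
\end{lem}

\begin{proof}
Let ${\cl T}\supset A$ be the $C^*$-algebra generated by the operators $\ell(\xi)$. It is an extension of ${\cl O}_{2m}$ by the compact operators, so it is nuclear. We have
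\[
[\ell(\xi),r(\eta)]=0,\qquad[\ell(\xi)^*,r(\eta)]=\langle\eta,\xi\rangle Q_0,
\]
so $\cl T$ and $J{\cl T}J$ commute modulo compact operators. Thus $a\otimes\bar b\mapsto aJbJ$ defines a $*$-homomorphism from the separable nuclear algebra ${\cl T}\otimes\bar{\cl T}$ into the Calkin algebra. By the Choi--Effros lifting theorem it has a unital c.p.\ lifting. This proves (A2).

The words $v$ in the letters $e_k,f_k$ form an orthonormal basis of $F$. Let $E_{vw}$ be the corresponding matrix units, and let $\ell_v$ be the operator of left concatenation by $v$. The operators $\ell_v\ell_w^*$ span a dense subspace of $\cl T$. Define a normal c.p.\ contraction on $B(F)$ by
\[
R(x)=\sum_{|v|=1}r(v)\,x\,r(v)^*.
\]
Then $\ell_v\ell_w^*=\sum_{n\ge0}R^n(E_{vw})$, and hence $\ell_v\ell_w^*-R(\ell_v\ell_w^*)=E_{vw}$. Put
\[
P_{ij}(x)=\sum_{n\ge0}R^n\big(Q_i(x-R(x))Q_j\big).
\]
On $Q_iB(F)Q_j$ the map $\sum_nR^n$ is the amplification $t\mapsto t\otimes1_F$. So $P_{ij}$ is normal, has finite rank, and satisfies $\|P_{ij}\|_{cb}\le2$. It fixes $\ell_v\ell_w^*$ when $(|v|,|w|)=(i,j)$ and kills it otherwise.

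For $0<s<1$, the series $\Phi_s=\sum_{i,j}s^{i+j}P_{ij}$ converges in c.b.\ norm. Let $D=\sum s^dQ_d$, so that $DR(x)D=s^2R(DxD)$. Comparing matrix entries, we find
\[
\Phi_s(x)=DxD+(1-s^2)\sum_{n\ge1}R^n(DxD).
\]
Thus $\Phi_s$ is c.p. It is also unital, so $\|\Phi_s\|_{cb}=1$. Put $P_d=\sum_{i+j=d}P_{ij}$. Letting $s\to1$ and taking long enough partial sums of $\sum_ds^dP_d$, we get normal finite rank maps of c.b.\ norm at most $2$ that converge pointwise to the identity on $\cl T$.

It remains to check that $P_d(M)\subset A$. Let $S$ be the antilinear map on $K$ with $Se_k=\lambda_k^{1/2}f_k$ and $Sf_k=\lambda_k^{-1/2}e_k$. Consider the Wick products
\[
W(\xi_1,\dots,\xi_d)=\sum_{i=0}^d\ell(\xi_1)\cdots\ell(\xi_i)\,\ell(S\xi_{i+1})^*\cdots\ell(S\xi_d)^*,
\]
the empty one being $1$. We have $W(e_k)=y_k$, $W(f_k)=\lambda_k^{-1/2}y_k^*$, and
\[
W(\xi_1)W(\xi_2,\dots,\xi_d)=W(\xi_1,\dots,\xi_d)+\langle\xi_2,S\xi_1\rangle W(\xi_3,\dots,\xi_d).
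\]
So their linear span is the unital $*$-algebra generated by the $y_k$'s. The map $P_d$ fixes the Wick products of length $d$ and kills the others. Being normal, it maps $M$ into the span of those of length $d$, which is a finite dimensional subspace of $A$.
\end{proof}

The last lemma works in the opposite direction. It shows that a factor must be solid if it is the only non-injective factor generated by a separable $C^*$-algebra.

\begin{lem}\label{solid}
Let $\pi$ be a factor representation of a separable $C^*$-algebra $A$, and let $M=\pi(A)''$. Let $D\subset M$ be a diffuse abelian von Neumann subalgebra that is the range of a faithful normal conditional expectation. If $P=D'\cap M$ is not injective, then $A$ has a non-injective factor representation disjoint from $\pi$. If $P$ is also semifinite, this representation can be chosen semifinite.
\end{lem}

\begin{proof}
The factor $M$ has separable predual. Choose a faithful normal state whose centralizer contains $D$, and let $M$ act on its GNS space, with cyclic vector $\Omega$. Then $uJuJ\Omega=\Omega$ for every unitary $u\in D$.

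Let $Z\supset D$ be the center of $P$. Since $Z'\cap M=P$, the algebra ${\cl R}=(JPJ)'$ is generated by $\pi(A)$ and by its own center $JZJ\simeq L_\infty(X,\mu)$. We disintegrate over this center:
\[
{\cl R}=\int^\oplus{\cl R}_t\,d\mu(t),\qquad\pi=\int^\oplus\pi_t\,d\mu(t),\qquad\Omega=\int^\oplus\Omega_t\,d\mu(t).
\]
For almost every $t$, ${\cl R}_t=\pi_t(A)''$ is a factor, and it is semifinite if $P$ is. Since ${\cl R}'=JPJ$ is not injective, ${\cl R}_t$ is non-injective on a set of positive measure \cite{C2}. So it suffices to show that almost every $\pi_t$ is disjoint from $\pi$.

Put $\omega_t(a)=\langle\pi_t(a)\Omega_t,\Omega_t\rangle$, and let $Y$ be the set of $t$ for which $\omega_t$ belongs to $M_*\subset A^*$. This set is measurable, because $M_*$ is norm separable and $t\mapsto\|\omega_t-f\|$ is measurable for each $f\in A^*$. Let $e\in JZJ$ be the projection associated with $Y$. For $g\in L_\infty(X,\mu)$ and $x\in\pi(A)$ we have
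\[
\langle x\,g\,e\,\Omega,\Omega\rangle=\int_Yg(t)\,\omega_t(x)\,d\mu(t).
\]
By Kaplansky's theorem and dominated convergence, this holds for all $x\in M$.

As $D$ is diffuse, it contains unitaries $u_n$ tending weak-$*$ to $0$. Taking $x=u_n$ and $g=Ju_nJ$, we get
\[
\|e\Omega\|^2=\langle e\,u_nJu_nJ\,\Omega,\Omega\rangle\le\int_Y|\omega_t(u_n)|\,d\mu(t)\to0.
\]
Hence $Y$ is null. For $t\notin Y$, the factor representation $\pi_t$ is not quasi-equivalent to $\pi$, so it is disjoint from $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{types}]
(i) For type ${\rm II}_1$ we take $C^*_\lambda({\bb F}_2)$ and use Theorem \ref{groups}. For type ${\rm II}_\infty$ we take $C^*_\lambda({\bb F}_2)\otimes K(\ell_2)$, whose bidual is $C^*_\lambda({\bb F}_2)^{**}\vt B(\ell_2)$. For type ${\rm III}_\lambda$ with $0<\lambda\le1$ we take the algebra \eqref{fock}, and apply Lemma \ref{focklem} and Corollary \ref{adm}.

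(ii) Let $M=\pi(A)''$ be a non-injective factor of type ${\rm III}_0$. By Connes's discrete decomposition \cite{C1}, $M=P\rtimes{\bb Z}$, where $P$ is of type ${\rm II}_\infty$ with diffuse center $D$, and $D'\cap M=P$. There are faithful normal conditional expectations $M\to P\to D$. If $P$ were injective, $M$ would be too. So Lemma \ref{solid} gives a non-injective semifinite factor representation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
Put $A_i=C^*_\lambda(G_i)$ and $M_i=VN(G_i)$. An irreducible representation of $B_1$ on a space $L$ gives a representation of $A_1\otimes B_1$ that generates the non-injective factor $M_1\vt B(L)$. By Corollary \ref{adm} for $A_2\otimes B_2$, this factor is a direct summand of $M_2\vt B_2^{**}$. Therefore
\[
M_1\vt B(L)\simeq M_2\vt Q
\]
for some factor $Q$ with separable predual. We need only show that $Q$ is of type I.

If it is not, then $Q$ has a faithful normal state with diffuse centralizer \cite[Lemma 2.1]{HU}. So it contains a diffuse abelian subalgebra $D$ that is the range of a faithful normal conditional expectation. The relative commutant of $1\otimes D$ is $M_2\vt(D'\cap Q)$, which is not injective. By Lemma \ref{solid}, the algebra $A_1\otimes K(L)$, which generates $M_1\vt B(L)$, has a second non-injective factor representation. This contradicts Theorem \ref{groups}.
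\end{proof}

\begin{rem}
The last proof works for any two separable $C^*$-algebras that are admissible in non-injective factors. In particular, let $A_\lambda$ be the algebra \eqref{fock} with $m=1$ and $\lambda_1=\lambda$. Then the algebras $A_\lambda\otimes{\cl O}_2$, $0<\lambda<1$, are pairwise non-isomorphic.
\end{rem}

\begin{rem}
By the main theorem of \cite{P4}, the semi-nuclear algebras $A_\lambda$ have similarity degree greater than $2$. So that theorem is strictly stronger than the partial result of \cite{P1}, and the type III case of its proof could not have been avoided by a general reduction to semifinite representations.
\end{rem}

\begin{rk}
We do not know which factors $M$ can occur in a decomposition $A^{**}=M\oplus N$ with $A$ separable and $N$ injective. Lemma \ref{solid} gives a necessary condition, and Corollary \ref{adm} a sufficient one. We also do not know what happens in higher rank. The first statement of Theorem \ref{groups} fails for $SL_3({\bb Z})$, as one sees by inducing from ${\bb Z}^2\rtimes SL_2({\bb Z})$. For a cocompact lattice in $SL_3({\bb R})$, it is conceivable that the regular representation is again the only non-injective tempered factor representation.
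\end{rk}

\end{document}
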